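\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scriptA}{\mathcal{A}}
\newcommand{\scriptF}{\mathcal{F}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[The Hausdorff--Young inequality on Lie groups]{On the best constant in the Hausdorff--Young inequality on Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we prove an $L^p$ profile inequality with constant one for the noncommutative Fourier transform, and use it to compute best constants in the Hausdorff--Young inequality for all $1<p<2$. On every Lie group, the best constant for functions supported near the identity tends to the Euclidean constant of Babenko and Beckner. This answers a question of Cowling, Martini, M\"uller, and Parcet. On simply connected solvable groups, the Euclidean constant is also the global best constant. In particular, we obtain the sharp inequalities for the Heisenberg groups and the Weyl transform, and we show that these have no extremizers. Klein and Russo proved the last statements in 1978 when $p'$ is an even integer.
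\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $G$ be a (second countable) Lie group of dimension $n\geq1$, with left Haar measure $dx$ and modular function $\Delta$. Throughout, $1<p<2$ and $q:=p'$. The Fourier transform of $f\in C_c(G)$ is the operator
$$
\scriptF f:\phi\mapsto f*(\Delta^{1/q}\phi)
$$
on $L^2(G)$. It belongs to the noncommutative Lebesgue space $L^q(\hat G)$ of the group von Neumann algebra, and Kunze \cite{Kunze} and Terp \cite{TerpFourier} proved the Hausdorff--Young inequality
\begin{equation}\label{E:HY}
\|\scriptF f\|_{L^q(\hat G)}\leq\|f\|_{L^p(G)}.
\end{equation}
If $G$ is unimodular and of type I, the left side has the familiar form
$$
\|\scriptF f\|_{L^q(\hat G)}^q=\int_{\hat G}\|\pi(f)\|_{S^q}^q\,d\pi,
$$
where $d\pi$ is the Plancherel measure and $S^q$ is the Schatten class.

For nonempty open $U\subseteq G$, we set
$$
H_p(G;U):=\sup_{0\neq f\in C_c(U)}\frac{\|\scriptF f\|_{L^q(\hat G)}}{\|f\|_{L^p(G)}},\qquad H_p(G):=H_p(G;G),\qquad H_p^{\loc}(G):=\inf_{U\ni e}H_p(G;U).
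$$
These numbers do not depend on the normalization of Haar measure. By the theorem of Babenko \cite{Babenko} and Beckner \cite{Beckner},
\begin{equation}\label{E:Beckner}
H_p(\R^n)=B_p^n,\qquad B_p:=\bigl(p^{1/p}q^{-1/q}\bigr)^{1/2},
\end{equation}
and Gaussians are extremal.

We consider two questions. The first goes back to Klein and Russo \cite{KleinRusso}, who showed that the Heisenberg group $\Heis^d$ has the same constant as $\R^{2d+1}$ when $q$ is an even integer. Is this true for all $p$? The second is due to Cowling, Martini, M\"uller, and Parcet \cite{CMMP}, who proved that $H_p^\loc(G)\geq B_p^n$ for every Lie group. Does equality always hold? We answer both affirmatively.

Fix a Euclidean norm on the Lie algebra of $G$, and let $U_\delta:=\exp\{|\xi|<\delta\}$.

\begin{theorem}\label{T:local}
Let $G$ be a Lie group of dimension $n$, and let $1<p<2$. There exist $C,\delta_0>0$ such that
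$$
B_p^n\leq H_p(G;U_\delta)\leq B_p^n+C\delta^{1/4},\qquad 0<\delta<\delta_0.
$$
In particular, $H_p^\loc(G)=B_p^n$.
\end{theorem}

The group need not be unimodular or of type I, and no symmetry is imposed on the functions. We do not expect the exponent $\frac14$ to be optimal.

Some restriction on the support is needed in general, since $H_p(G)=1$ for compact $G$. For a large class of groups, however, it can be dropped.

\begin{theorem}\label{T:solvable}
If $G$ is a connected, simply connected, solvable Lie group of dimension $n$, then $H_p(G)=B_p^n$ for all $1<p<2$.
\end{theorem}

This covers all simply connected nilpotent groups and the $ax+b$ group. The Heisenberg case has an equivalent formulation in terms of the Weyl transform, which takes a function $f$ on $\R^d\times\R^d$ to the operator $Wf$ on $L^2(\R^d)$ with kernel
\begin{equation}\label{E:Weyl}
Wf(x,y):=\int_{\R^d}f(a,y-x)e^{\pi ia\cdot(x+y)}\,da.
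\end{equation}

\begin{corollary}\label{C:Weyl}
For $d\geq1$ and $1<p<2$, the inequalities
\begin{equation}\label{E:Heis and Weyl}
\|\scriptF F\|_{L^q(\hat{\Heis^d})}\leq B_p^{2d+1}\|F\|_{L^p(\Heis^d)},\qquad \|Wf\|_{S^q}\leq B_p^{2d}\|f\|_{L^p(\R^{2d})}
\end{equation}
hold, and both constants are best possible.
\end{corollary}

The constants in \eqref{E:Heis and Weyl} are approached by functions that concentrate at a point. In contrast with the Euclidean case, they are never attained.

\begin{theorem}\label{T:no extremizers}
For $d\geq 1$ and $1<p<2$, both inequalities in \eqref{E:Heis and Weyl} are strict for every nonzero $L^p$ function.
\end{theorem}

Our strategy has a parallel in the work of Flock and Stovall \cite{FS} on extremizing sequences for $L^p\to L^q$ adjoint restriction to the sphere. To make up for the missing Hilbert space structure, they introduce localization operators and show by interpolation that their norms tend to exactly one. A function can then be compared with its profiles without losing a constant factor, which reduces the extremal problem to a single profile. A profile that concentrates is compared with a scale-invariant model, in their case the paraboloid.

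Our localization operators take values in Schatten classes, and our model is the Lie algebra, regarded as an abelian group. In \cite{FS}, the images of distinct profiles separate in space, and the Br\'ezis--Lieb lemma decouples their $L^q$ norms. Here, the images are noncommuting operators which do not separate. Theorem~\ref{T:operators}, which handles them, is the main new ingredient.

\subsection*{Outline of paper}
Section~\ref{S:prior} reviews earlier work and records the results that we quote. In Section~\ref{S:statements}, we state the profile inequality, first for integral operators and then for functions on a group. These two versions are proved in Sections~\ref{S:operators} and~\ref{S:localization}. In Section~\ref{S:local}, we analyze concentrating profiles and prove Theorem~\ref{T:local}. Section~\ref{S:solvable} contains the proof of Theorem~\ref{T:solvable}, and Section~\ref{S:Heisenberg} treats the Heisenberg groups.

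\subsection*{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$, where $C$ may depend on $p$, on the dimensions involved, and on the group and the norm on its Lie algebra. We identify an integral operator with its kernel. Haar measure of a set $V$ is denoted by $|V|$, and the Laplacian in a variable $u\in\R^m$ by $\nabla_u^2$.

\section{Prior results}\label{S:prior}

The article \cite{CMMP} contains a detailed history of the problem. Fournier \cite{Fournier} showed that a unimodular group has constant $1$ exactly when it has a compact open subgroup. Lieb \cite{Lieb} proved that Gaussians are the only extremizers on $\R^n$.

To our knowledge, sharp constants on noncommutative groups without compact open subgroups have required either that $q$ be an even integer or that the functions have some symmetry. For even $q$, the quantity $\|\scriptF f\|_q^q$ is the value at $e$ of a $q$-fold convolution, so sharp forms of Young's inequality apply. This is how Klein and Russo \cite{KleinRusso} obtained Corollary~\ref{C:Weyl} and the nonexistence of extremizers for those exponents; see also \cite{EymardTerp} for the $ax+b$ group. The sharp Young inequality is known on simply connected solvable groups \cite{Nielsen}, and locally on all Lie groups \cite{BBBCF}. For general $p$, the constants in Theorem~\ref{T:local} and Corollary~\ref{C:Weyl} were found in \cite{CMMP} for central functions on compact groups and for polyradial functions on $\Heis^d$, respectively. Theorem~\ref{T:local} for tori is due to Andersson, Sj\"olin, and Kamaly (see \cite{Sjolin,CMMP}).

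Without symmetry, Baklouti, Smaoui, and Ludwig \cite{BSL} proved $H_p(G)\leq B_p^{n-k/2}$ for simply connected nilpotent $G$, where $k$ is the largest dimension of a coadjoint orbit. On $\Heis^d$, this gives $B_p^{d+1}$.

The circle of ideas in \cite{FS} has recently been applied to the hyperbolic paraboloid \cite{BOS}.

We draw on several sources. The heat flow in Section~\ref{S:operators} is a noncommutative version of Janson's proof of complex hypercontractivity \cite{Janson}. Second derivatives of Schatten norms were used to prove sharp inequalities by Ball, Carlen, and Lieb \cite{BCL}. Iterating a Gaussian localization over a rapidly decreasing sequence of scales, as we do in Section~\ref{S:local}, is the method of Bennett, Bez, Buschenhenke, Cowling, and Flock \cite{BBBCF} for the nonlinear Brascamp--Lieb inequality. Compressions of convolution operators into Schatten classes appear in the work of Caspers and de la Salle \cite{CdlS}.

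We close this section by stating what we need about $L^r(\hat G)$, in a normalization that treats left and right alike. Let $d\mu:=\Delta^{-1/2}dx$. This measure is invariant under inversion, and from now on $\|f\|_p$ means $\|f\|_{L^p(G,\mu)}$ for functions on $G$. Let $\scriptA$ be the span of $C_c(G)*C_c(G)$. For $f\in\scriptA$ and $1\leq r\leq\infty$, let $T_rf$ be the closed operator on $L^2(G,dx)$ with kernel
\begin{equation}\label{E:Tr}
f(xy^{-1})\bigl(\Delta(x)\Delta(y)\bigr)^{-\frac1{2r'}}.
\end{equation}
The following facts are standard \cite{TerpInterp,TerpFourier}; see also \cite{CdlS,CMMP}.

\smallskip
\noindent(a) We have $T_rf\in L^r(\hat G)$. The spaces $L^r(\hat G)$ form an isometric complex interpolation scale, in which the operators $T_rf$, $1\leq r\leq\infty$, are identified with one another. The norm of $T_\infty f$ is its operator norm. The norm of $T_1f$ is the Fourier algebra norm of $f$, that is, the infimum of $\|a\|_{L^2(dx)}\|b\|_{L^2(dx)}$ over representations $f=\langle\lambda(\cdot)a,b\rangle$, where $\lambda$ is the left regular representation.

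\smallskip
\noindent(b) The space $T_p\scriptA$ is dense in $L^p(\hat G)$. The dual of $L^p(\hat G)$ is $L^q(\hat G)$, and the pairing of $T_qf$ with $T_ph$ is $\int f\bar h\,d\mu$.

\smallskip
We set $N(f):=\|T_qf\|_{L^q(\hat G)}$. Comparing kernels, we see that $\scriptF f=T_q(\Delta^{1/2p}f)$. Also, $\|\Delta^{1/2p}f\|_p=\|f\|_{L^p(dx)}$. Thus \eqref{E:HY} reads
\begin{equation}\label{E:HY N}
N(f)\leq\|f\|_p,
\end{equation}
so $N$ extends continuously to $L^p(\mu)$, and $H_p(G;U)$ is the supremum of $N(f)/\|f\|_p$ over $C_c(U)$. Both $N(f)$ and $\|f\|_p$ are preserved by the normalized left translations
\begin{equation}\label{E:translation}
f\mapsto\Delta(a)^{1/2p}f(a^{-1}\cdot),\qquad a\in G,
\end{equation}
which multiply $T_qf$ on the left by the unitary $\lambda(a)$. For $G=\R^n$, we have $N(f)=\|\hat f\|_q$.

Finally, we use the following case of Russo's Hausdorff--Young inequality for integral operators \cite{Russo}. If $V$ is a finite measure space and $K\in L^2(V\times V)$, then
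\begin{equation}\label{E:Russo}
\|K\|_{S^q}\leq|V|^{1/q}\max\Bigl\{\sup_x\|K(x,\cdot)\|_{L^p(V)},\ \sup_y\|K(\cdot,y)\|_{L^p(V)}\Bigr\}.
\end{equation}

\section{A sharp $L^p$ profile inequality}\label{S:statements}

In this section, we state our main tool. It bounds the Fourier transform of a function by those of its localized pieces, which we call profiles. In \cite{FS}, profiles are weak limits and form a countable family. Ours are obtained by multiplying by translates of the Gaussian
$$
g_\sigma(\eta):=\bigl(\tfrac p{\pi\sigma^2}\bigr)^{\frac m{2p}}e^{-|\eta|^2/\sigma^2},\qquad\eta\in\R^m,\quad\sigma>0,
$$
which is normalized so that $\|g_\sigma\|_{L^p(\R^m)}=1$. The first version involves no group.

\begin{theorem}[Profile inequality for operators]\label{T:operators}
Let $V$ be a $\sigma$-finite measure space, let $\ell:V\to\R^m$ be measurable, and let $K\in L^2(V\times V)$. For $\sigma>0$ and $\eta\in\R^m$, set
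$$
K^\eta(x,y):=g_\sigma\bigl(\ell(x)-\ell(y)-\eta\bigr)K(x,y).
$$
Then
\begin{equation}\label{E:operators}
\|K\|_{S^q}^p\leq\int_{\R^m}\|K^\eta\|_{S^q}^p\,d\eta.
\end{equation}
\end{theorem}

It is essential that the constant in \eqref{E:operators} is $1$, because we will apply the inequality an unbounded number of times.

On a group, we would like $\ell(x)-\ell(y)$ to be a function of $xy^{-1}$, which amounts to $\ell$ being a homomorphism. A simple Lie group has no nontrivial homomorphisms into $\R^m$, so the second version allows an error. For a compact set $V\subseteq G$ of positive measure, let
$$
\omega_V(z):=\frac{|V\cap zV|}{|V|}.
$$

\begin{theorem}[Profile inequality on a group]\label{T:groups}
Let $V\subseteq G$ be compact with $|V|>0$, and let $\Omega\subseteq G$ be a Borel set. Let $\ell:V\to\R^m$ and $\ell_0:\Omega\to\R^m$ be Borel maps, and let $\chi:\R^m\to[0,1]$ be continuous. Assume that for some $\sigma>0$ and $0<\eps\leq1$:\\
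\emph{(i)} $\omega_V\geq1-\eps$ on $\Omega$;\\
\emph{(ii)} $|\ell(x)-\ell(y)-\ell_0(xy^{-1})|\leq\eps\sigma$ whenever $x,y\in V$ and $xy^{-1}\in\Omega$;\\
\emph{(iii)} $\|(1-\chi)g_\sigma\|_{L^p(\R^m)}\leq\eps$.\\
Let $f$ be bounded, compactly supported, and zero off $\Omega$, and define the profiles
$$
f^\eta(z):=f(z)\,(\chi g_\sigma)\bigl(\ell_0(z)-\eta\bigr),\qquad\eta\in\R^m.
$$
Then, with $C$ depending only on $m$ and $p$,
\begin{gather}
\label{E:Lp profiles}
\int_{\R^m}\|f^\eta\|_p^p\,d\eta\leq\|f\|_p^p,\\
\label{E:Lq profiles}
N(f)\leq\Bigl(\int_{\R^m}N(f^\eta)^p\,d\eta\Bigr)^{1/p}+C\eps\|f\|_p.
\end{gather}
\end{theorem}

Together, \eqref{E:Lp profiles} and \eqref{E:Lq profiles} say that $N(f)/\|f\|_p$ exceeds the corresponding ratio for the best profile by at most $C\eps$.

\section{Proof of the profile inequality for operators}\label{S:operators}

We begin with the second variation of the Schatten norm. Set $s:=q-1>1$, and note that
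$$
p-1=\tfrac1s,\qquad q-p=s-\tfrac1s.
$$
If $\phi\in C^2(\R)$, then $\Tr\phi(\cdot)$ is a $C^2$ function on Hermitian matrices. For $\Lambda=\operatorname{diag}(\lambda_j)$ and Hermitian $Z$,
\begin{equation}\label{E:DK}
\Tr\phi(\Lambda+\tau Z)=\Tr\phi(\Lambda)+\tau\sum_j\phi'(\lambda_j)Z_{jj}+\frac{\tau^2}2\sum_{j,k}\frac{\phi'(\lambda_j)-\phi'(\lambda_k)}{\lambda_j-\lambda_k}|Z_{jk}|^2+o(\tau^2),
\end{equation}
where the quotient means $\phi''(\lambda_j)$ if $\lambda_j=\lambda_k$ (see \cite[Section~V.3]{Bhatia}). We take $\phi=|\cdot|^q$. For any square matrix $M$,
$$
\|M\|_{S^q}^q=\tfrac12\Tr\phi\begin{pmatrix}0&M\\M^*&0\end{pmatrix},
$$
so $\|M\|_{S^q}^q$ is a $C^2$ function of the real and imaginary parts of the entries. Given a square matrix $A$, we define a real linear form $L$ and a real quadratic form $Q$ by
\begin{equation}\label{E:LQ}
\|A+\tau E\|_{S^q}^q=\|A\|_{S^q}^q+q\tau L(E)+\tfrac q2\tau^2Q(E)+o(\tau^2),\qquad\tau\in\R.
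\end{equation}
The next lemma compares the second variations in the directions $E$ and $iE$, by means of
\begin{equation}\label{E:def D}
D(E):=Q(E)-(q-p)L(E)^2-(p-1)Q(iE).
\end{equation}

\begin{lemma}\label{L:Hessian}
If $\|A\|_{S^q}\leq1$, then $D(E)\geq0$ for all $E$. More precisely, if $A=\operatorname{diag}(a_j)$ with $a_j\geq0$, then
\begin{equation}\label{E:D lower}
D(E)\geq\sum_{j,k:\,a_j\neq a_k}c(a_j,a_k)|E_{jk}|^2,
\end{equation}
where $c(a,b)=c(b,a)>0$ depends only on $a$, $b$, and $q$.
\end{lemma}

\begin{proof}
Multiplying $A$ and $E$ on the left and right by unitaries, we may assume that $A=\operatorname{diag}(a_j)$ with $a_j\geq0$. Write $E=X+iY$ with $X$ and $Y$ Hermitian. For $M=A+\tau E$, the block matrix above is unitarily equivalent to
$$
\begin{pmatrix}A+\tau X&-i\tau Y\\i\tau Y&-A-\tau X\end{pmatrix}.
$$
Hence \eqref{E:DK} gives
$$
L(E)=\sum_ja_j^sX_{jj},\qquad Q(E)=\sum_{j,k}\bigl(\alpha_{jk}|X_{jk}|^2+\beta_{jk}|Y_{jk}|^2\bigr),
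$$
where
$$
\alpha_{jk}:=\frac{a_j^s-a_k^s}{a_j-a_k},\qquad\beta_{jk}:=\frac{a_j^s+a_k^s}{a_j+a_k}.
$$
If $a_j=a_k$, these are to be read as $\alpha_{jk}=sa_j^{s-1}$ and $\beta_{jk}=a_j^{s-1}$.

If $a_j>a_k>0$ and $a_j/a_k=e^{2\theta}$, then
$$
\frac{\alpha_{jk}}{\beta_{jk}}=\frac{\tanh s\theta}{\tanh\theta}\in(1,s),
$$
because $\tanh$ is strictly increasing and strictly concave on $(0,\infty)$. If $a_j>a_k=0$, then $\alpha_{jk}=\beta_{jk}>0$. Consequently, $\alpha_{jk}-\beta_{jk}/s$ and $\beta_{jk}-\alpha_{jk}/s$ are always nonnegative, and both are positive when $a_j\neq a_k$. In that case, let $c(a_j,a_k)$ be the smaller of the two.

Since $iE=-Y+iX$,
\begin{align*}
Q(E)-\tfrac1sQ(iE)&=\sum_{j,k}\bigl(\alpha_{jk}-\tfrac1s\beta_{jk}\bigr)|X_{jk}|^2+\sum_{j,k}\bigl(\beta_{jk}-\tfrac1s\alpha_{jk}\bigr)|Y_{jk}|^2\\
&\geq\bigl(s-\tfrac1s\bigr)\sum_ja_j^{s-1}X_{jj}^2+\sum_{a_j\neq a_k}c(a_j,a_k)\bigl(|X_{jk}|^2+|Y_{jk}|^2\bigr).
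\end{align*}
By Cauchy--Schwarz and $\sum_ja_j^{s+1}\leq1$, we have $L(E)^2\leq\sum_ja_j^{s-1}X_{jj}^2$. Finally, $|E_{jk}|^2+|E_{kj}|^2=2|X_{jk}|^2+2|Y_{jk}|^2$, and \eqref{E:D lower} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:operators}]
We first treat matrices. Let $K=(K_{jk})$ be a nonzero square matrix, and let $z_j\in\R^m$ be the values of $\ell$. For $t\geq0$ and $w=u+iv\in\C^m$, set
$$
M(t,w)_{jk}:=K_{jk}\exp\bigl(-t|z_j-z_k|^2+w\cdot(z_j-z_k)\bigr),\qquad\Psi(t,u):=\|M(t,u)\|_{S^q}^p.
$$
We use three properties of $M$. It is holomorphic in $w$. It satisfies $\partial_tM=-\sum_{r=1}^m\partial_{w_r}^2M$. And $M(t,u+iv)$ is conjugate to $M(t,u)$ by the unitary $\operatorname{diag}(e^{iv\cdot z_j})$, so that $\Theta:=\|M\|_{S^q}^q$ does not depend on $v$.

We claim that
\begin{equation}\label{E:subsolution}
\partial_t\Psi+\tfrac1p\nabla_u^2\Psi\geq0.
\end{equation}
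Fix $(t,u)$. By homogeneity, we may assume that $A:=M(t,u)$ has norm $1$. Set $E_r:=\partial_{w_r}M(t,u)$ and $F:=\sum_r\partial_{w_r}^2M(t,u)$. By \eqref{E:LQ} and the chain rule, at the point $(t,u)$,
\begin{gather*}
\partial_t\Theta=-qL(F),\qquad\partial_{u_r}\Theta=qL(E_r),\\
\nabla_u^2\Theta=qL(F)+q\sum_rQ(E_r),\qquad\nabla_v^2\Theta=-qL(F)+q\sum_rQ(iE_r).
\end{gather*}
The last quantity vanishes, so $L(F)=\sum_rQ(iE_r)$. Since $\Psi=\Theta^{p/q}$ and $\Theta=1$ at this point,
$$
\partial_t\Psi=-pL(F),\qquad\tfrac1p\nabla_u^2\Psi=L(F)+\sum_r\bigl(Q(E_r)-(q-p)L(E_r)^2\bigr).
$$
Adding, we obtain the identity
\begin{equation}\label{E:flow identity}
\partial_t\Psi+\tfrac1p\nabla_u^2\Psi=\sum_{r=1}^mD(E_r).
\end{equation}
Now \eqref{E:subsolution} follows from Lemma~\ref{L:Hessian}.

Let $\gamma_t(u):=(\frac p{4\pi t})^{m/2}e^{-p|u|^2/4t}$, which solves $\partial_t\gamma=\frac1p\nabla_u^2\gamma$. For bounded $t$, the norm of $M(t,u)$ lies between $ce^{-C|u|}$ and $Ce^{C|u|}$, with constants depending on the data. Thus $\Psi$ and the derivatives in \eqref{E:subsolution} grow at most exponentially in $u$, and we may integrate by parts:
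$$
\frac d{dt}\int\Psi(t,u)\gamma_t(u)\,du=\int\bigl(\partial_t\Psi+\tfrac1p\nabla_u^2\Psi\bigr)\gamma_t\,du\geq0.
$$
The integral on the left tends to $\Psi(0,0)=\|K\|_{S^q}^p$ as $t\searrow0$. At $t=\sigma^{-2}$, the substitution $u=2t\eta$ turns it into
$$
\bigl(\tfrac{pt}\pi\bigr)^{m/2}\int\bigl\|\bigl(K_{jk}e^{-t|z_j-z_k-\eta|^2}\bigr)_{j,k}\bigr\|_{S^q}^p\,d\eta=\int\|K^\eta\|_{S^q}^p\,d\eta.
$$
This proves \eqref{E:operators} for matrices.

Next, suppose that $V$ has finite measure and $\ell$ is bounded. We approximate $K$ in $L^2(V\times V)$, and $\ell$ uniformly, by functions that are constant on the cells of a finite partition of $V$ (for $K$, on products of cells). The matrix case applies to the approximants. The $S^q$ norm is at most the $L^2$ norm of the kernel, and the integrands in \eqref{E:operators} are dominated by a fixed Gaussian in $\eta$, so we may pass to the limit.

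In general, we exhaust $V$ by sets of finite measure on which $\ell$ is bounded. Compressing to such a set does not increase $\|K^\eta\|_{S^q}$, and the compressions of $K$ converge to $K$ in $S^q$.
\end{proof}

\section{Localization operators: Proof of Theorem~\ref{T:groups}}\label{S:localization}

To apply Theorem~\ref{T:operators}, we must pass from $L^q(\hat G)$ to $S^q$ and back without losing a constant. Our argument resembles that of Flock and Stovall for their vector-valued localization operators in \cite[Sections~5 and~6]{FS}. Interpolation shows that localization is a contraction for both dual exponents, and localization followed by its adjoint is close to the identity.

Fix a compact set $V\subseteq G$ with $|V|>0$. For bounded $f$ and $1\leq r\leq\infty$, let $\Pi_rf$ be the operator on $L^2(V,dx)$ with kernel
$$
\Pi_rf(x,y):=|V|^{-1/r}f(xy^{-1})\bigl(\Delta(x)\Delta(y)\bigr)^{-\frac1{2r'}}.
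$$

\begin{lemma}\label{L:localization}
Let $f$ be bounded and compactly supported.\\
\emph{(i)} If $K$ is a kernel on $V\times V$ with $|K|\leq|\Pi_qf|$ pointwise, then $\|K\|_{S^q}\leq\|f\|_p$.\\
\emph{(ii)} We have $N(\omega_Vf)\leq\|\Pi_qf\|_{S^q}\leq N(f)$.\\
\emph{(iii)} If $\omega_V\geq1-\eps$ wherever $f\neq0$, then $0\leq N(f)-\|\Pi_qf\|_{S^q}\leq\eps\|f\|_p$.
\end{lemma}

\begin{proof}
For fixed $y$, the substitution $x=zy$, $dx=\Delta(y)\,dz$ gives
\begin{equation}\label{E:substitution}
\int_G\phi(xy^{-1})\bigl(\Delta(x)\Delta(y)\bigr)^{-1/2}dx=\int_G\phi\,d\mu.
\end{equation}
Since $\mu$ is invariant under inversion, the same holds if we fix $x$ and integrate in $y$. Taking $\phi=|f|^p$, we obtain (i) from \eqref{E:Russo}.

For (ii), we first observe that
\begin{equation}\label{E:contraction}
\|\Pi_rh\|_{S^r}\leq\|T_rh\|_{L^r(\hat G)},\qquad h\in\scriptA,\quad1\leq r\leq\infty;
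\end{equation}
compare \cite{CdlS}. When $r=\infty$, the operator $\Pi_\infty h$ is a compression of $T_\infty h$. When $r=1$ and $h=\langle\lambda(\cdot)a,b\rangle$, we have
$$
h(xy^{-1})=\langle\lambda(y^{-1})a,\lambda(x^{-1})b\rangle.
$$
This exhibits $|V|\,\Pi_1h$ as a product of two Hilbert--Schmidt operators, of norms $|V|^{1/2}\|a\|_{L^2(dx)}$ and $|V|^{1/2}\|b\|_{L^2(dx)}$. These two arguments apply to arbitrary elements of the endpoint spaces. Since $\Delta$ is bounded above and below on $V$, replacing $1/r$ by a complex parameter yields an analytic family, and the imaginary part of the parameter contributes only unitary factors. Thus \eqref{E:contraction} follows from fact (a) of Section~\ref{S:prior} by complex interpolation.

By (i) and \eqref{E:HY N}, both $\|\Pi_qf\|_{S^q}$ and $N(f)$ are continuous in the $L^p$ norm of $f$. Hence the case $r=q$ of \eqref{E:contraction} extends to our $f$, which proves the second inequality in (ii).

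For the first, let $h\in\scriptA$. The substitution used in \eqref{E:substitution} gives
$$
\Tr\bigl(\Pi_qf\,(\Pi_ph)^*\bigr)=\frac1{|V|}\int_V\int_V(f\bar h)(xy^{-1})\bigl(\Delta(x)\Delta(y)\bigr)^{-1/2}dx\,dy=\int_G\omega_Vf\,\bar h\,d\mu.
$$
By H\"older's inequality for Schatten norms and the case $r=p$ of \eqref{E:contraction}, this is at most $\|\Pi_qf\|_{S^q}\|T_ph\|_{L^p(\hat G)}$ in absolute value. Fact (b) now yields $N(\omega_Vf)\leq\|\Pi_qf\|_{S^q}$.

Finally, (iii) follows from (ii) and the bound $N((1-\omega_V)f)\leq\eps\|f\|_p$, which comes from \eqref{E:HY N}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:groups}]
Inequality \eqref{E:Lp profiles} follows from Fubini's theorem and $\|\chi g_\sigma\|_{L^p(\R^m)}\leq1$.

Set $K:=\Pi_qf$. By Lemma~\ref{L:localization}(iii) and Theorem~\ref{T:operators},
\begin{equation}\label{E:first step}
N(f)\leq\Bigl(\int\|K^\eta\|_{S^q}^p\,d\eta\Bigr)^{1/p}+\eps\|f\|_p.
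\end{equation}
If $|\zeta'-\zeta|\leq\eps\sigma$, the mean value theorem gives $|g_\sigma(\zeta')-g_\sigma(\zeta)|\leq C\eps g_{2\sigma}(\zeta)$, and so
$$
|g_\sigma(\zeta')-(\chi g_\sigma)(\zeta)|\leq k(\zeta):=C\eps g_{2\sigma}(\zeta)+(1-\chi(\zeta))g_\sigma(\zeta).
$$
By hypothesis (iii), $\|k\|_{L^p(\R^m)}\lesssim\eps$. By hypothesis (ii), we have the pointwise bound
$$
|K^\eta-\Pi_qf^\eta|\leq\bigl|\Pi_q\bigl(f\,k(\ell_0-\eta)\bigr)\bigr|.
$$
Parts (i) and (ii) of Lemma~\ref{L:localization} therefore give
$$
\|K^\eta\|_{S^q}\leq N(f^\eta)+\|f\,k(\ell_0-\eta)\|_p.
$$
The $L^p(d\eta)$ norm of the last term is $\|k\|_{L^p(\R^m)}\|f\|_p$. Inserting this into \eqref{E:first step} and using Minkowski's inequality proves \eqref{E:Lq profiles}.
\end{proof}

\section{Concentrating profiles: Proof of Theorem~\ref{T:local}}\label{S:local}

Dilation of the Lie algebra is in general not a symmetry of our problem, but it is an approximate one at small scales. We first make this precise for regular functions, and then use the profile inequality to remove the regularity.

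We identify the Lie algebra with $\R^n$, and normalize Haar measure so that $dx=J(\xi)\,d\xi$ in exponential coordinates, with $J(0)=1$. For $f$ supported near $e$, let $\tilde f:=f\circ\exp$, extended by zero. We write $\nabla f$ for the gradient with respect to a left invariant frame. Then $\|\nabla f\|_p$ is preserved by \eqref{E:translation}, and for $f\in C_c^\infty(U_\delta)$,
\begin{equation}\label{E:coordinates}
\|f\|_p=(1+O(\delta))\|\tilde f\|_{L^p(\R^n)},\qquad\|\nabla\tilde f\|_{L^p(\R^n)}\lesssim\|\nabla f\|_p\lesssim\|\nabla\tilde f\|_{L^p(\R^n)}.
\end{equation}

Throughout this section, $\delta$ is sufficiently small, and
$$
R:=\delta^{3/4},\qquad\tilde V:=\{|\xi|\leq R\},\qquad V:=\exp\tilde V.
$$
Define $b$ by $\log(\exp\xi\exp(-\zeta))=\xi-\zeta+b(\xi,\zeta)$. This function is smooth, vanishes to second order at the origin, and is zero when $\xi=\zeta$. Hence on $\tilde V\times\tilde V$,
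\begin{equation}\label{E:BCH}
|\nabla b|\lesssim R,\qquad|b(\xi,\zeta)|\lesssim R|\xi-\zeta|.
\end{equation}
In particular, if either $|\xi-\zeta|$ or $|\xi-\zeta+b|$ is less than $\delta$, then $|\xi-\zeta|\leq2\delta$ and
\begin{equation}\label{E:b small}
|b(\xi,\zeta)|\lesssim\delta^{7/4}.
\end{equation}
Also, if $z\in U_\delta$, then $V\cap zV\supseteq U_{R-C\delta}$. Therefore
\begin{equation}\label{E:omega}
1-\omega_V\lesssim\delta/R=\delta^{1/4}\qquad\text{on }U_\delta.
\end{equation}

\begin{lemma}\label{L:flat}
For $f\in C_c^\infty(U_\delta)$,
$$
\Bigl|N(f)-\|\hat{\tilde f}\|_{L^q(\R^n)}\Bigr|\lesssim\delta^{1/4}\|f\|_p+\delta^{7/4}\|\nabla f\|_p.
$$
\end{lemma}

\begin{proof}
Consider the kernels on $\tilde V\times\tilde V$, with Lebesgue measure,
$$
K_\theta(\xi,\zeta):=|\tilde V|^{-1/q}\tilde f\bigl(\xi-\zeta+\theta b(\xi,\zeta)\bigr),\qquad\theta=0,1.
$$
Lemma~\ref{L:localization}(iii), applied on the group $\R^n$, gives
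$$
\|K_0\|_{S^q}=\|\hat{\tilde f}\|_{L^q(\R^n)}+O(\delta^{1/4}\|f\|_p).
$$
The operator $\Pi_qf$ is unitarily equivalent to $(|\tilde V|/|V|)^{1/q}\rho K_1\rho$, where $\rho$ is multiplication by $J^{1/2}(\Delta\circ\exp)^{-1/2p}$. Both this function and $|\tilde V|/|V|$ are $1+O(R)$. So by \eqref{E:omega}, Lemma~\ref{L:localization}(iii), and \eqref{E:HY N},
$$
\|K_1\|_{S^q}=N(f)+O(\delta^{1/4}\|f\|_p).
$$

It remains to compare $K_0$ with $K_1$. By \eqref{E:b small},
$$
|K_1-K_0|(\xi,\zeta)\lesssim|\tilde V|^{-1/q}\delta^{7/4}\int_0^1\bigl|\nabla\tilde f\bigl(\xi-\zeta+\theta b(\xi,\zeta)\bigr)\bigr|\,d\theta.
$$
By \eqref{E:BCH}, the argument of $\nabla\tilde f$ is a uniformly bi-Lipschitz function of $\xi\in\tilde V$ for fixed $\zeta$, and of $\zeta\in\tilde V$ for fixed $\xi$. Thus each row and column of $K_1-K_0$ has $L^p$ norm $O(|\tilde V|^{-1/q}\delta^{7/4}\|\nabla f\|_p)$. By \eqref{E:Russo}, $\|K_1-K_0\|_{S^q}\lesssim\delta^{7/4}\|\nabla f\|_p$.
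\end{proof}

For $A,\kappa\geq0$, let $\mathbf P(\delta;A,\kappa)$ denote the statement that
$$
N(f)\leq A\|f\|_p+\kappa\|\nabla f\|_p\qquad\text{for all }f\in C_c^\infty(U_\delta).
$$
The next lemma transfers such a statement to a larger scale without increasing $\kappa$.

\begin{lemma}\label{L:induction}
There is a constant $C$, independent of $\delta$, $A$, and $\kappa$, such that
$$
\mathbf P(\delta^{6/5};A,\kappa)\quad\text{implies}\quad\mathbf P\bigl(\delta;\,A+C\delta^{1/4}+C\kappa\delta^{-3/2},\,\kappa\bigr).
$$
\end{lemma}

\begin{proof}
We apply Theorem~\ref{T:groups} with $m=n$, $\Omega=U_\delta$, $\sigma=\delta^{3/2}$, and with $\ell$ and $\ell_0$ both equal to $\log$. We take $\chi=\chi_0(\delta^{-5/4}\cdot)$, where $\chi_0$ is a fixed smooth cutoff supported in the unit ball and equal to $1$ near the origin. The hypotheses hold with $\eps=C\delta^{1/4}$. Indeed, (i) is \eqref{E:omega}, (ii) follows from \eqref{E:b small}, and (iii) holds because $\delta^{5/4}/\sigma=\delta^{-1/4}$.

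Let $f\in C_c^\infty(U_\delta)$. The profile $f^\eta$ is smooth, and it vanishes unless $|\eta|\leq2\delta$. On its support, $|\log x-\eta|\leq\delta^{5/4}$, and so
$$
\exp(-\eta)x\in U_{C\delta^{5/4}}\subseteq U_{\delta^{6/5}}.
$$
By our hypothesis and invariance under \eqref{E:translation},
$$
N(f^\eta)\leq A\|f^\eta\|_p+\kappa\|\nabla f^\eta\|_p.
$$
Since $\|\nabla(\chi g_\sigma)\|_{L^p(\R^n)}\lesssim\sigma^{-1}$, the product rule and Fubini's theorem give
$$
\Bigl(\int\|\nabla f^\eta\|_p^p\,d\eta\Bigr)^{1/p}\leq\|\nabla f\|_p+C\sigma^{-1}\|f\|_p.
$$
The lemma follows from \eqref{E:Lp profiles}, \eqref{E:Lq profiles}, and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
For $k\geq0$, let $\rho_k:=\delta^{(6/5)^k}$. By Lemma~\ref{L:flat}, \eqref{E:coordinates}, and Beckner's inequality \eqref{E:Beckner}, the statement
$$
\mathbf P\bigl(\rho_k;\,B_p^n+C\rho_k^{1/4},\,C\rho_k^{7/4}\bigr)
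$$
holds for every $k$. Applying Lemma~\ref{L:induction} $k$ times, we find that for $f\in C_c^\infty(U_\delta)$,
$$
N(f)\leq\Bigl(B_p^n+C\sum_{j=0}^k\rho_j^{1/4}+C\rho_k^{7/4}\sum_{j=0}^{k-1}\rho_j^{-3/2}\Bigr)\|f\|_p+C\rho_k^{7/4}\|\nabla f\|_p.
$$
The first sum is $O(\delta^{1/4})$. The second is $O(\rho_{k-1}^{-3/2})=O(\rho_k^{-5/4})$. Letting $k\to\infty$ gives
$$
N(f)\leq(B_p^n+C\delta^{1/4})\|f\|_p,
$$
and the upper bound follows by density.

The lower bound is due to \cite{CMMP}, and it also follows from Lemma~\ref{L:flat}. Fix a nonzero $\phi\in C_c^\infty(\R^n)$, and define $f_\rho$ by $\tilde f_\rho=\phi(\cdot/\rho)$. Then $f_\rho\in C_c^\infty(U_{C\rho})$ and $\|\nabla f_\rho\|_p\leq C\rho^{-1}\|f_\rho\|_p$, with $C$ depending on $\phi$. Hence
$$
N(f_\rho)/\|f_\rho\|_p\to\|\hat\phi\|_{L^q(\R^n)}/\|\phi\|_{L^p(\R^n)}\qquad\text{as }\rho\to0.
$$
The supremum of the right side over $\phi$ is $B_p^n$.
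\end{proof}

\section{Proof of Theorem~\ref{T:solvable}}\label{S:solvable}

On a solvable group, we can localize one direction at a time until the support is small. To keep track of this process, we define, for a closed subgroup $S\subseteq G$,
$$
h(S):=\sup_{\substack{\Gamma\subseteq S\\ \Gamma\text{ compact, nonempty}}}\ \inf_{\substack{U\supseteq\Gamma\\U\text{ open in }G}}H_p(G;U).
$$
Thus $h(G)=H_p(G)$ and $h(\{e\})=H_p^\loc(G)$.

\begin{lemma}\label{L:descent}
Let $S$ be a closed amenable subgroup of a Lie group $G$, and let $\ell:S\to\R$ be a continuous homomorphism with kernel $S'$. Then $h(S)\leq h(S')$.
\end{lemma}

\begin{proof}
Choose a submanifold $\Sigma$ through $e$ such that $(a,w)\mapsto aw$ is a diffeomorphism from $S\times\Sigma$ onto an open subset of $G$. (If $S$ is open, then $\Sigma=\{e\}$.) In these coordinates, left Haar measure on $G$ is the product of left Haar measure on $S$ and a smooth positive measure on $\Sigma$. We extend $\ell$ to $S\Sigma$ by $\ell(aw):=\ell(a)$, so that
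\begin{equation}\label{E:equivariance}
\ell(ax)=\ell(a)+\ell(x),\qquad a\in S,\quad x\in S\Sigma.
\end{equation}

Fix a nonempty compact set $\Gamma\subseteq S$ and $0<\eps<1$. The set $\Gamma':=S'\cap\Gamma^{-1}\Gamma$ is compact, so it has an open neighborhood $U'$ with $H_p(G;U')\leq h(S')+\eps$. If $x,y\in\Gamma$ and $\ell(x)=\ell(y)$, then $x^{-1}y\in\Gamma'$. By compactness, there are therefore $r>0$ and an open set $U^0$ with $\Gamma\subseteq U^0\subseteq S\Sigma$ such that
\begin{equation}\label{E:slab}
x,y\in U^0\ \text{ and }\ |\ell(x)-\ell(y)|\leq2r\quad\Longrightarrow\quad x^{-1}y\in U'.
\end{equation}
Let $\chi:\R\to[0,1]$ be continuous, supported in $[-r,r]$, and equal to $1$ near $0$. Choose $\sigma$ so small that $\|(1-\chi)g_\sigma\|_{L^p(\R)}\leq\eps$.

By amenability, there is a compact set $\Phi\subseteq S$ of positive measure such that, for each $a\in\Gamma$, the set $\Phi\cap a\Phi$ has at least $1-\eps/2$ times the left Haar measure of $\Phi$. Let $V:=\Phi\Sigma_0$, where $\Sigma_0$ is a compact neighborhood of $e$ in $\Sigma$. Then $\omega_V\geq1-\eps/2$ on $\Gamma$.

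The function $\omega_V$ is continuous. The function $\ell(zy)-\ell(y)-\ell(z)$ is defined and continuous for $(z,y)$ near $\Gamma\times V$, and by \eqref{E:equivariance} it vanishes on $\Gamma\times V$. Hence there is an open set $U$ with $\Gamma\subseteq U\subseteq U^0$ such that
$$
\omega_V(z)\geq1-\eps,\qquad|\ell(zy)-\ell(y)-\ell(z)|\leq\eps\sigma,\qquad z\in U,\quad y\in V.
$$
Thus Theorem~\ref{T:groups} applies with $m=1$, $\Omega=U$, and $\ell_0=\ell$.

If $f\in C_c(U)$, then by \eqref{E:slab} each profile $f^\eta$ is supported in a left translate of $U'$. So $N(f^\eta)\leq(h(S')+\eps)\|f^\eta\|_p$. By \eqref{E:Lp profiles} and \eqref{E:Lq profiles},
$$
H_p(G;U)\leq h(S')+\eps+C\eps,
$$
with $C$ depending only on $p$. Since $\eps$ and $\Gamma$ were arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:solvable}]
There is a chain of closed subgroups
$$
G=G_0\supseteq G_1\supseteq\dots\supseteq G_n=\{e\}
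$$
in which $G_{j+1}$ is normal in $G_j$ and $G_j/G_{j+1}\cong\R$; see \cite[Section~3.18]{Varadarajan}. Each $G_j$ is solvable, and hence amenable. By Lemma~\ref{L:descent},
$$
H_p(G)=h(G_0)\leq h(G_1)\leq\dots\leq h(G_n)=H_p^\loc(G)\leq H_p(G).
$$
Theorem~\ref{T:local} completes the proof.
\end{proof}

\section{The Heisenberg groups: Proofs of Corollary~\ref{C:Weyl} and Theorem~\ref{T:no extremizers}}\label{S:Heisenberg}

We realize $\Heis^d$ as $\R^d\times\R^d\times\R$, with the product
$$
(a,b,t)(a',b',t')=\bigl(a+a',\,b+b',\,t+t'+\tfrac12(a'\cdot b-a\cdot b')\bigr).
$$
Its Schr\"odinger representations are $\pi_\lambda(a,b,t)\phi(x)=e^{2\pi i\lambda(t+a\cdot x+a\cdot b/2)}\phi(x+b)$, and the Plancherel measure is $|\lambda|^d\,d\lambda$. Write
$$
F^\lambda(a,b):=\int F(a,b,t)e^{2\pi i\lambda t}\,dt,\qquad\tau_\lambda f(a,b):=|\lambda|^{-d/p}f(a/\lambda,b).
$$
Then $\tau_\lambda$ is an isometry of $L^p(\R^{2d})$, and $\pi_\lambda(F)=|\lambda|^{-d/q}W\tau_\lambda F^\lambda$. Consequently,
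\begin{equation}\label{E:Plancherel}
\|\scriptF F\|_{L^q(\hat{\Heis^d})}^q=\int_\R\|W\tau_\lambda F^\lambda\|_{S^q}^q\,d\lambda.
\end{equation}
The reduction to the Weyl transform below is that of \cite{KleinRusso}.

\begin{proof}[Proof of Corollary~\ref{C:Weyl}]
The assertion about $\Heis^d$ is a case of Theorem~\ref{T:solvable}. Let $W_p$ be the norm of $W:L^p\to S^q$. It is finite, by interpolation between $p=1$ and $p=2$. By \eqref{E:Plancherel}, Minkowski's inequality, and \eqref{E:Beckner} in the variable $t$,
\begin{equation}\label{E:chain}
\|\scriptF F\|_{L^q(\hat{\Heis^d})}\leq W_p\Bigl(\int\|F^\lambda\|_{L^p(\R^{2d})}^q\,d\lambda\Bigr)^{1/q}\leq W_pB_p\|F\|_{L^p(\Heis^d)}.
\end{equation}
Thus $W_p\geq B_p^{2d}$.

Conversely, let $F(a,b,t)=f(a,b)e^{-\eps t^2-2\pi it}$, with $f\in C_c(\R^{2d})$. As $\eps\to0$, the integral in \eqref{E:Plancherel} concentrates at $\lambda=1$, where $\|W\tau_\lambda f\|_{S^q}$ is continuous. Gaussians are extremal for \eqref{E:Beckner}, so
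$$
\frac{\|\scriptF F\|_{L^q(\hat{\Heis^d})}}{\|F\|_{L^p(\Heis^d)}}\to B_p\frac{\|Wf\|_{S^q}}{\|f\|_{L^p(\R^{2d})}}.
$$
Therefore $B_pW_p\leq B_p^{2d+1}$.
\end{proof}

To rule out extremizers, we examine the case of equality in \eqref{E:subsolution}. We use the theorem of Potapov and Sukochev \cite{PS} that $\|\cdot\|_{S^q}^q$ is twice Fr\'echet differentiable on $S^q$ for $q>2$. In particular, for $A\in S^q$, the expansion \eqref{E:LQ} defines bounded forms $L$ and $Q$ on $S^q$, and we define $D$ by \eqref{E:def D}.

\begin{proof}[Proof of Theorem~\ref{T:no extremizers}]
By density, \eqref{E:Plancherel} and \eqref{E:chain} hold for all $F\in L^p(\Heis^d)$. If $F\neq0$ is extremal, then the first inequality in \eqref{E:chain} is an equality, so $\tau_\lambda F^\lambda$ is a nonzero extremizer for $W$ for some $\lambda$. It therefore suffices to treat $W$.

Suppose that $f\neq0$ is extremal for $W$. By \eqref{E:Weyl}, multiplying $f$ by a function of $b$ multiplies the kernel $Wf(x,y)$ by the same function of $y-x$. Let $f^\eta(a,b):=f(a,b)g_\sigma(b-\eta)$. Theorem~\ref{T:operators} with $\ell(x)=-x$, extended from $L^2\cap L^p$ to $L^p$ by density, gives
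$$
W_p^p\|f\|_p^p=\|Wf\|_{S^q}^p\leq\int\|Wf^\eta\|_{S^q}^p\,d\eta\leq W_p^p\int\|f^\eta\|_p^p\,d\eta=W_p^p\|f\|_p^p.
$$
By continuity in $\eta$, every $f^\eta$ is extremal, for every $\sigma>0$.

For $t>0$ and $w\in\C^d$, set
$$
M(t,w):=W\bigl(fe^{-t|b|^2+w\cdot b}\bigr).
$$
This is a smooth $S^q$-valued function. It is holomorphic in $w$, it satisfies $\partial_tM=-\sum_r\partial_{w_r}^2M$, and $M(t,u+iv)=e^{-iv\cdot x}M(t,u)e^{iv\cdot x}$. These are the three properties used to derive \eqref{E:flow identity}, so that identity remains valid for $\Psi(t,u):=\|M(t,u)\|_{S^q}^p$. On the other hand, we have just shown that
$$
\Psi(t,u)=W_p^p\int|f|^pe^{-pt|b|^2+pu\cdot b}\,da\,db,
$$
and so $\partial_t\Psi+\frac1p\nabla_u^2\Psi=0$. Multiplying $f$ by a constant, we may assume that $A:=M(1,0)$ has norm $1$. With $E_r:=\partial_{w_r}M(1,0)$, we conclude that
\begin{equation}\label{E:D vanishes}
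\sum_{r=1}^dD(E_r)=0.
\end{equation}

After adjoining an infinite-dimensional summand on which all our operators vanish, we may choose orthonormal bases $\{e_j\}$ and $\{e_j'\}$ with $Ae_j=a_je_j'$ and $a_j\geq0$. For $E\in S^q$, write $E_{jk}:=\langle Ee_k,e_j'\rangle$. If only finitely many of these entries are nonzero, then $D(E)$ is computed within a finite diagonal block of $A$, and \eqref{E:D lower} holds by Lemma~\ref{L:Hessian}. Finite truncations of $E$ converge in $S^q$, so \eqref{E:D lower} holds for all $E\in S^q$. By \eqref{E:D vanishes}, the operator $E:=E_1$ satisfies
\begin{equation}\label{E:block}
E_{jk}=0\qquad\text{whenever }a_j\neq a_k.
\end{equation}

Let $P$ be the projection onto the top eigenspace of the nonzero compact operator $A^*A$. For $v\in\R$, set
$$
Z(v):=e^{-ivx_1}A^*Ae^{ivx_1},\qquad P(v):=e^{-ivx_1}Pe^{ivx_1}.
$$
Then $Z$ is differentiable in norm, and $Z'(0)=i(A^*E-E^*A)$. By \eqref{E:block}, $Z'(0)$ commutes with $P$. Since $P(v)$ is the Riesz projection of $Z(v)$ at its top eigenvalue, it is differentiable in norm, and
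$$
P'(0)=\frac1{2\pi i}\oint(\zeta-Z(0))^{-1}Z'(0)(\zeta-Z(0))^{-1}\,d\zeta,
$$
where the contour is a small circle about that eigenvalue. This integral vanishes, because the integrand has a pure double pole on the range of $P$ and is holomorphic on the orthogonal complement.

By the group property, $P'(v)=0$ for all $v$. Hence the range of $P$ is a nonzero, finite-dimensional subspace of $L^2(\R^d)$ that is invariant under multiplication by $e^{ivx_1}$ for all $v\in\R$. Such a subspace contains a common eigenvector of these operators, which must be supported in a hyperplane. This is a contradiction.
\end{proof}

\end{document}
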